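\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newlist{Cases}{enumerate}{1}
\setlist[Cases,1]{label={\textsc{Case} \textup{\arabic*}},wide,labelwidth=!,labelindent=0pt,itemsep=4pt}

\begin{document}

\title{A Walk with Knuth and Stolarsky}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An addition chain builds a number $n$ from $1$ by repeatedly adding two numbers that are already available.
Knuth and Stolarsky conjectured in 1969 that this takes at least $\lfloor\log_2 n\rfloor+\lceil\log_2\nu(n)\rceil$ additions, where $\nu(n)$ is the number of ones in the binary expansion of $n$.
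Sch\"onhage came within an additive constant of this bound in 1975.
In this article we prove the conjecture.
We show that a shortest chain either splits into two cheaper ones, or gives rise to a walk which is dominated by a canonical one built from the Fermat numbers.
The same analysis proves Altman's conjecture that the addition chain defects in $[0,k]$ have order type $\omega^k$.
\end{abstract}

\maketitle

\section{Introduction}

How many multiplications are needed to compute $x^n$ from $x$?
The question goes back to Dellac in 1894 and Scholz in 1937, and it is among the oldest in algebraic complexity; see \cite[\S4.6.3]{Knuth} for its history.
The answer is the least length $\ell(n)$ of an \emph{addition chain} for $n$, that is, a sequence leading from $1$ to $n$ in which every new entry is a sum of two earlier ones.
A step can at most double the largest entry, so $\lambda(n)=\lfloor\log_2n\rfloor$ steps are needed for reasons of size alone.
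The difficulty lies in the number $s(n)=\ell(n)-\lambda(n)$ of remaining steps, which are called \emph{small}.

Consider for example the chain
\[1,\ 2,\ 3,\ 6,\ 12,\ 15,\ 30,\ 60,\ 120,\ 240,\ 255,\]
which computes $255=(2+1)(2^2+1)(2^4+1)$ with three small steps.
If we change the base from $2$ to $1$ in this expression we obtain $8$, which is the number $\nu(255)$ of ones in the binary expansion of $255$.
Each small step has doubled the number of ones.
Knuth \cite{Knuth} and Stolarsky \cite{Stolarsky} conjectured in 1969 that no chain does better, so that
\begin{equation}\label{eqKS}
\nu(n)\leq 2^{s(n)}\qquad\text{for all }n\geq1.
\end{equation}

To see why this is not obvious, replace the last two entries of our chain by $135=(2+1)(2^2+1)(2^3+1)$.
Base change gives $8$ again, but the final addition has carried us past $128$, and only two small steps remain.
The conjecture survives because the same addition causes carries, leaving $135=2^7+2^2+2+1$ with four ones.
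Must every small step saved in this way be paid for by losing half of the ones?
We will show that it must.

The inequality \eqref{eqKS} was proved for $s(n)=1$ by Gioia, Subbarao and Sugunamma \cite{GSS}, for $s(n)=2$ by Knuth \cite{Knuth}, and for $s(n)=3$ by Thurber \cite{Thurber}.
Computer searches, notably by Clift, have covered a few further values; see \cite{Flammenkamp}.
For arbitrary $n$, the best result that we know of is Sch\"onhage's bound \cite{Schonhage},
\[\ell(n)\geq\log_2n+\log_2\nu(n)-2.13,\]
which is still the one quoted in recent work \cite{DDV}.
It allows $\nu(n)$ to exceed the conjectured value by a factor of more than four.
We prove \eqref{eqKS} for all $n$, and in particular replace $2.13$ by the optimal constant $1$.

Our strategy has a parallel in the work of Fern\'andez-Duque and Weiermann \cite{FW} on Goodstein sequences.
They show that among all terms for a given number, the greedy normal form is extremal under base change.
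This lets them rewrite numbers freely and bound any resulting `walk' by a single canonical process.
Here we change the base downwards.
The freedom to rewrite lets us replace the term given by a chain with a sum of two terms, each for a number with fewer small steps.
This works unless the chain is \emph{critical}, meaning that it barely passes a power of two, as happens for $135$.
A critical chain determines a walk towards that power of two, and we bound every such walk by the greedy one, $3\cdot5\cdot17\cdot257\cdots$.

Two other ingredients have precedents.
Bounding a chain by a product of factors $1+2^{-m}$, sorted by size, is an idea from Sch\"onhage's proof.
Comparing a sequence with a greedy one through its partial products is the method of Soundararajan \cite{Sound} for Egyptian fractions, and Fermat-type products play a similar extremal role in Nielsen's bound for odd perfect numbers \cite{Nielsen}.
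The new points are the reduction to critical chains, and estimates for such chains which are precise enough to lose no constant.
From the literature on addition chains we assume only Knuth's case $s(n)=2$, and no machine computation is involved.
\medskip

\paragraph{\bf Layout.}
Section~\ref{secChains} fixes notation and states the main theorem, and Section~\ref{secSplit} reduces it to critical chains.
Section~\ref{secLevels} estimates the size and divisibility of the numbers obtained by omitting some of the additions in a chain.
These estimates are used in Section~\ref{secWalks} to turn critical chains into walks, which are then bounded in Section~\ref{secMax}.
Section~\ref{secProof} completes the proof and draws some consequences, and Section~\ref{secDefects} proves a conjecture of Altman \cite{Altman} on order types.

\section{Addition Chains and Base Change}\label{secChains}

Throughout, $\log$ is the logarithm to base $2$ and $\ln$ is the natural logarithm.
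For a non-zero integer $m$, we write $v(m)$ for the exponent of $2$ in $m$.
The \emph{odd part} of $m>0$ is $m/2^{v(m)}$.

An \emph{addition chain} for $n$ of \emph{length} $r$ is a sequence $1=a_0<a_1<\dots<a_r=n$ such that each $a_i$ with $i>0$ is a sum of two earlier entries, possibly equal.
The least such $r$ is $\ell(n)$.
Dropping the requirement that the sequence be increasing does not change $\ell(n)$, since we may sort the entries and discard repetitions and entries above $n$.
Following Altman \cite{Altman}, the \emph{defect} of $n$ is $\delta(n)=\ell(n)-\log n$.
Every chain satisfies $a_i\leq2a_{i-1}$, and a chain for $m$ may be continued by $m$ times a chain for $n$.
Hence
\[\delta(n)\geq0,\qquad s(n)=\lceil\delta(n)\rceil,\qquad\delta(mn)\leq\delta(m)+\delta(n).\]

As in the multiplicative notation system of \cite[\S4]{FW}, we consider \emph{terms} built from $1$ using $\sigma+\tau$ and $2\cdot\tau$, where $2$ is regarded as the base.
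A chain unfolds into a term if we read each doubling as a multiplication by the base.
For real $b\geq1$, let ${\uparrow}^b\tau$ be the value of $\tau$ with the base replaced by $b$.
The \emph{normal form} of $n$ is its binary expansion $\sum_i\epsilon_i2^i$, and we set ${\uparrow}^b_2n=\sum_i\epsilon_ib^i$, so that $\nu(n)={\uparrow}^1_2n$.
Base-change maximality states that ${\uparrow}^b\tau\leq{\uparrow}^b_2n$ whenever $\tau$ has value $n$ and $b>2$ is an integer.
For $b=1$ the normal form is still extremal, now in the opposite direction.
This is a familiar fact about binary digits.

\begin{lemma}\label{lemBase}
If $\tau$ has value $n$, then $\nu(n)\leq{\uparrow}^1\tau$.
In particular, $\nu(m+n)\leq\nu(m)+\nu(n)$.
\end{lemma}

\begin{proof}
Multiplying out $\tau$ expresses $n$ as a sum of ${\uparrow}^1\tau$ powers of two.
Merging two equal powers lowers the number of summands, and repeating this leads to the binary expansion.
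For the second claim, let $\tau$ be the sum of two normal forms.
\end{proof}

We can now state our main result.

\begin{theorem}\label{theoMain}
For every $n\geq1$ we have $\nu(n)\leq2^{s(n)}$. Equivalently,
\[\ell(n)\geq\lfloor\log n\rfloor+\lceil\log\nu(n)\rceil.\]
\end{theorem}

The proof will be completed in Section~\ref{secProof}.
It uses the following part of Knuth's classification of the numbers with two small steps.

\begin{theorem}[{\cite[\S4.6.3, Theorem C]{Knuth}}]\label{theoKnuth}
If $s(n)=2$, then $\nu(n)\leq4$.
\end{theorem}

We will work with the usual graph of a chain \cite{Knuth}.
From here to the end of Section~\ref{secWalks}, fix $n$ and a shortest chain $a_0,\dots,a_r$ for $n$, and write $\lambda=\lambda(n)$.
For each $i>0$, choose $j,k<i$ with $a_i=a_j+a_k$ and call them the \emph{parents} of $i$.
The graph has vertices $0,\dots,r$ and an edge from each $i>0$ to each of its two parents; if $j=k$, these are distinct parallel edges.
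Paths are directed sequences of edges, and may be empty.
By induction, there are $a_i$ paths from $i$ to $0$.

A \emph{full path} is a path from $r$ to $0$, and the \emph{flow} $\varphi(e)$ of an edge $e$ is the number of full paths containing $e$.
The vertices reachable from $r$ form a chain for $n$, so by minimality all vertices are reachable, and every edge lies on a full path.
Since no path contains both of the edges leaving a vertex, $0<\varphi(e)<n$.

\begin{lemma}\label{lemDelete}
Let $T$ be a set of edges with distinct initial vertices, and let $N$ be the number of full paths avoiding $T$.
Then $N\geq1$ and $\ell(N)\leq r-|T|$.
\end{lemma}

\begin{proof}
For each vertex, count the paths from it to $0$ which avoid $T$.
This gives a sequence leading from $1$ to $N$, in which $|T|$ of the new entries repeat an earlier entry and the other $r-|T|$ are sums of two earlier entries.
\end{proof}

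\section{Splitting a Chain}\label{secSplit}

Each edge $e$ gives a new way of writing $n$, namely as $(n-\varphi(e))+\varphi(e)$.
Lemma~\ref{lemDelete} bounds the defect of the first summand.
In this section we show that the second summand obeys the same bound, however small it may be.

\begin{lemma}\label{lemSplit}
For every edge $e$, both $\delta(n-\varphi(e))$ and $\delta(\varphi(e))$ are at most $r-1-\log(n-\varphi(e))$.
\end{lemma}

\begin{proof}
The first bound is Lemma~\ref{lemDelete} with $T=\{e\}$.
For the second, let $e$ lead from $i$ to $k$.
Let $b_h$ be the number of paths from $h$ to $0$ avoiding $e$, and let $M_h$ be the number of paths from $h$ to $i$.
Thus $b_r=n-\varphi(e)$ and $M_ra_k=\varphi(e)$.
We have $M_h=0$ for $h<i$ and $M_i=1$.
If $h>i$ has parents $p,q$, then $M_h=M_p+M_q$ and $b_h=b_p+b_q$.

Call such an $h>i$ \emph{idle} if $M_p=0$ or $M_q=0$, and let $t_h$ be the number of idle vertices that are at most $h$.
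If $h$ is idle, then $M_h$ is zero or repeats an earlier value, so
\begin{equation}\label{eqM}
\ell(M_r)\leq r-i-t_r.
\end{equation}
We claim that, for every $h$,
\begin{equation}\label{eqb}
b_h\leq a_{i-1}2^{t_h}\max\{M_h,1\}.
\end{equation}
For $h\leq i$ this holds because $b_h$ is one of $a_0,\dots,a_{i-1}$.
If $h>i$ has parents $p,q$, induction yields
\[b_h\leq a_{i-1}2^{t_{h-1}}\big(\max\{M_p,1\}+\max\{M_q,1\}\big).\]
The last factor equals $M_h$ if $h$ is not idle, and is at most $2\max\{M_h,1\}$ if $h$ is idle.
This proves \eqref{eqb}.

Finally, $a_{i-1}\leq2^{i-1-k}a_k$ gives $\delta(a_k)\leq k-\log a_k\leq i-1-\log a_{i-1}$.
Since $M_r\geq1$, we conclude from \eqref{eqM} and \eqref{eqb} that
\[\delta(\varphi(e))\leq\delta(M_r)+\delta(a_k)\leq r-1-\log\big(a_{i-1}2^{t_r}M_r\big)\leq r-1-\log b_r.\qedhere\]
\end{proof}

\begin{definition}
The chain, with its choice of parents, is \emph{critical} if $n-\varphi(e)<2^\lambda$ for every edge $e$.
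\end{definition}

\begin{proposition}\label{propSplit}
If the chain is not critical, then $n=n'+n''$ for positive integers $n',n''$ with $s(n'),s(n'')\leq s(n)-1$.
\end{proposition}

\begin{proof}
Choose $e$ with $n-\varphi(e)\geq2^\lambda$.
By Lemma~\ref{lemSplit}, the defects of $n'=n-\varphi(e)$ and $n''=\varphi(e)$ are at most the integer $r-1-\lambda=s(n)-1$.
\end{proof}

For example, the chain $1,2,3,5,10,20,23$ has two small steps, and the edge from $23$ to $3$ splits $23$ as $20+3$, with $s(20)=s(3)=1$.
On the other hand, the chain for $135$ from the introduction is critical, as its least flow is $15$.

\section{Levels and Jumps}\label{secLevels}

To treat critical chains we will remove all additions that are not essentially doublings, and then restore them in order of importance.
We need to know how large the intermediate numbers are, and which powers of two divide them.
The results of this section do not assume that the chain is critical.

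\subsection{Counting Paths}

Define the \emph{level} $L(i)$ of a vertex as follows.
Set $L(0)=0$.
If the parents of $i>0$ have the same level $t$, then $L(i)=t+1$ and we call $i$ \emph{balanced}.
Otherwise, $L(i)$ is the larger of their levels, and the edge from $i$ to the parent of smaller level is a \emph{jump}.
(Thus $L(i)$ is the Horton--Strahler number of the tree obtained by unfolding the graph from $i$.)
Let $E$ be the set of jumps.
For $e\in E$, let $e^+$ and $e^-$ be the levels of its initial and final vertices, so that $e^+>e^-$.

Put $d=L(r)$.
Levels do not increase along paths, so all levels are at most $d$.
Each of the levels $1,\dots,d$ occurs, and its least vertex is balanced.
We write the number of balanced vertices as $d+u$, so that $u\geq0$ and
\begin{equation}\label{eqLength}
r=d+u+|E|.
\end{equation}
A level is \emph{simple} if it contains exactly one balanced vertex.
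At most $u$ of the levels $1,\dots,d$ are not simple.

Let $J(i,i')$ be the number of paths from $i$ to $i'$ without jumps.
By induction, $J(i,0)=2^{L(i)}$.
Since $J(i,i')J(i',0)\leq J(i,0)$, it follows that
\begin{equation}\label{eqJ}
J(i,i')\leq2^{L(i)-L(i')}.
\end{equation}
A path without jumps descends one level at a time, and it leaves each level from a balanced vertex.
So, if $j$ is the balanced vertex of a simple level and $L(i')<L(j)\leq L(i)$, then $J(i,i')=J(i,j)J(j,i')$.
The case $i'=0$ determines $J(i,j)$, and we obtain
\begin{equation}\label{eqFactor}
J(i,i')=2^{L(i)-L(j)}J(j,i').
\end{equation}

A jump $e$ with initial vertex $i'$ is a \emph{half jump} if $e^+<d$, the level $e^++1$ is simple, and its balanced vertex $j$ satisfies $J(j,i')=1$.

\begin{lemma}\label{lemSegment}
Let $e$ be a jump with initial vertex $i'$, and suppose that $J(i,i')>0$.
Let $\Delta=L(i)-e^+$, and let $q$ be the number of levels in $(e^+,L(i)]$ that are not simple.
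Put $\epsilon=1$ if $e$ is a half jump and $\Delta>0$, and $\epsilon=0$ otherwise.
Then
\[J(i,i')\leq2^{\Delta-\epsilon}\qquad\text{and}\qquad v(J(i,i'))\geq\Delta-\epsilon-2q.\]
\end{lemma}

\begin{proof}
If $(e^+,L(i)]$ contains no simple level, then $\epsilon=0$ and $q=\Delta$, so \eqref{eqJ} suffices.
Otherwise, let $e^++1+p$ be the least simple level in this interval and let $j$ be its balanced vertex.
Then $p\leq q$, and $J(i,i')=2^{\Delta-1-p}J(j,i')$ by \eqref{eqFactor}.
\begin{Cases}
\item ($p>0$). Then $\epsilon=0$, and the claims follow from \eqref{eqJ} and $1+p\leq2q$.
\item ($p=0$). By \eqref{eqJ}, $J(j,i')\in\{1,2\}$, and the value is $1$ exactly when $e$ is a half jump.
Hence $J(i,i')=2^{\Delta-\epsilon}$.\qedhere
\end{Cases}
\end{proof}

For $S\subseteq E$, let $w(S)$ be the number of full paths whose set of jumps is exactly $S$.
Thus $n=\sum_Sw(S)$ and $w(\varnothing)=2^d$.
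Call $S$ a \emph{route} if $w(S)>0$.
The elements of a route can be listed in a unique way as $e_1,\dots,e_t$ with
\begin{equation}\label{eqRoute}
d\geq e_1^+>e_1^-\geq e_2^+>e_2^-\geq\dots\geq e_t^+>e_t^-,
\end{equation}
and every path counted by $w(S)$ meets them in this order.
We define the \emph{cost} of a route by
\[c(S)=\sum_{e\in S}(e^+-e^-)+\eta(S),\]
where $\eta(S)$ is the number of half jumps $e\in S$ such that no jump in $S$ ends at level $e^+$.

\begin{lemma}\label{lemRoute}
If $S$ is a route, then $w(S)\leq2^{d-c(S)}$ and $v(w(S))\geq d-2u-c(S)$.
\end{lemma}

\begin{proof}
List $S$ as in \eqref{eqRoute}, let $e_k$ lead from $i'_k$ to $i_k$, and put $i_0=r$.
Then
\[w(S)=2^{L(i_t)}\prod_{k=1}^tJ(i_{k-1},i'_k).\]
Apply Lemma~\ref{lemSegment} to the $k$-th factor, with parameters $\Delta_k,q_k,\epsilon_k$.
We have $L(i_t)+\sum_k\Delta_k=d-\sum_k(e_k^+-e_k^-)$.
If $e_k$ is a half jump, then $e_k^+<d$, so by \eqref{eqRoute} we have $\Delta_k>0$ exactly when no jump in $S$ ends at level $e_k^+$.
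Hence $\sum_k\epsilon_k=\eta(S)$.
Finally, the intervals $(e_k^+,L(i_{k-1})]$ are disjoint, so $\sum_kq_k\leq u$.
\end{proof}

\begin{example}\label{exFib}
In the chain $1,2,3,5,8,13$, the levels are $0,1,1,2,2,3$.
The jumps lead from $3$ to $1$ and from $8$ to $3$, and both are half jumps.
Each has cost $2$ by itself, but together they have cost $3$.
Accordingly, the four routes give $13=8+2+2+1$.
\end{example}

\subsection{Choosing Weights}

As the example shows, cost is not additive.
We will replace it by an additive quantity which bounds it from both sides in the required sense.
Given real \emph{weights} $(m_e)_{e\in E}$, write $m(S)=\sum_{e\in S}m_e$.
Say that $K\subseteq E$ is \emph{initial} if $K=\{e\in E:m_e\leq\mu\}$ for some real $\mu$.
In particular, $\varnothing$ and $E$ are initial.

\begin{lemma}\label{lemWeights}
There are weights $m_e\geq1$ such that
\[m(S)\leq c(S)\leq m(K)\]
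whenever $S$ is a route and $K\supseteq S$ is initial.
\end{lemma}

\begin{proof}
For $0\leq t\leq d$, let $I_t$ be the set of jumps $e$ with $e^-=t$, and let $O_t$ be the set of half jumps $e$ with $e^+=t$.
Put $\chi_e=1$ if $e$ is a half jump and $\chi_e=0$ otherwise.
For $\theta=(\theta_0,\dots,\theta_d)\in[0,1]^{d+1}$, consider the weights
\[m_e=e^+-e^-+\chi_e\theta_{e^+}-\theta_{e^-},\]
which lie in $[0,d+1]$.
Let $\alpha_t$ and $\beta_t$ be the least weights on $I_t$ and $O_t$, respectively, where the minimum of the empty set is taken to be $d+2$.
Replacing each $\theta_t$ by the point of $[0,1]$ nearest to $\theta_t+\alpha_t-\beta_t$ defines a continuous map of the cube to itself.
By Brouwer's theorem it has a fixed point $\theta$, and we use the corresponding weights.

At a fixed point, $\alpha_t<\beta_t$ forces $\theta_t=0$ and $\alpha_t>\beta_t$ forces $\theta_t=1$.
Therefore:
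\begin{enumerate}[label=(\roman*)]
\item\label{itIn} if $\theta_t>0$ and $e\in I_t$, then some $e'\in O_t$ has $m_{e'}\leq m_e$;
\item\label{itOut} if $\theta_t<1$ and $e\in O_t$, then some $e'\in I_t$ has $m_{e'}\leq m_e$.
\end{enumerate}
Suppose that $m_e<1$ for some $e$, and choose such an $e$ with $e^-$ least.
Then $\theta_{e^-}>0$, so \ref{itIn} gives a jump of weight less than $1$ which starts at level $e^-$ and hence ends below it.
This contradiction shows that all weights are at least $1$.

Now let $S$ be a route.
By \eqref{eqRoute}, it contains at most one element of each $I_t$ and of each $O_t$.
Comparing the definitions level by level, we find that $c(S)-m(S)=\sum_t\gamma_t$, where
\[\gamma_t=\begin{cases}
\theta_t&\text{if $S$ meets $I_t$ but not $O_t$,}\\
1-\theta_t&\text{if $S$ meets $O_t$ but not $I_t$,}\\
0&\text{otherwise.}
\end{cases}\]
In particular, $m(S)\leq c(S)$.

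Let $K\supseteq S$ be initial, and suppose that $\gamma_t>0$.
In the first case \ref{itIn} provides an element of $O_t\cap(K\setminus S)$, and in the second case \ref{itOut} provides an element of $I_t\cap(K\setminus S)$.
Charge $\gamma_t$ to this element.
A jump $e$ can only be charged as a member of $O_{e^+}$ or of $I_{e^-}$, so its total charge is at most
\[\chi_e\theta_{e^+}+1-\theta_{e^-}\leq m_e.\]
Hence $c(S)-m(S)\leq m(K\setminus S)$, as required.
\end{proof}

The weights need not be integers; in Example~\ref{exFib}, the proof gives both jumps weight $3/2$.
Fix weights as in the lemma, put $y_e=2^{-m_e}\leq1/2$, and for $K\subseteq E$ define
\[n_K=\sum_{S\subseteq K}w(S),\qquad P(K)=\prod_{e\in K}(1+y_e),\qquad Y(K)=\prod_{e\in K}y_e.\]
Thus $n_K$ counts the full paths avoiding $E\setminus K$, and it grows from $n_\varnothing=2^d$ to $n_E=n$.

\begin{proposition}\label{propTrunc}
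Let $K\subseteq E$.
\begin{enumerate}
\item\label{itSize} We have $n\leq2^dP(E)$ and $n-n_K\leq2^d\big(P(E)-P(K)\big)$.
\item\label{itDiv} If $K$ is initial, then $2^{v(n_K)}\geq2^{d-2u}Y(K)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemmas~\ref{lemRoute} and~\ref{lemWeights}, $w(S)\leq2^d\prod_{e\in S}y_e$ for every $S\subseteq E$.
Summing over all $S$, or over all $S\not\subseteq K$, gives the first item.
If $K$ is initial, the same lemmas give $v(w(S))\geq d-2u-m(K)$ for every route $S\subseteq K$, and the second item follows.
\end{proof}

\section{Walks}\label{secWalks}

In a critical chain, the numbers $n_K$ remain below $2^\lambda$ until the last jump is restored.
Being divisible by large powers of two, they cannot come too close to $2^\lambda$ on the way.
The following definition records these constraints without reference to a chain.

\begin{definition}\label{defWalk}
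Let $f,g\geq1$ be integers.
A \emph{walk of length $f$ past $2^g$} consists of real numbers $1/2\geq y_1\geq\dots\geq y_f>0$ and $z>0$ such that, writing $P_k=\prod_{i\leq k}(1+y_i)$ and $Y_k=\prod_{i\leq k}y_i$,
\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} $z\leq P_f-2^g$;
\item\label{W2} $z<P_f-P_{f-1}$;
\item\label{W3} $z\leq P_f-P_k-Y_k$ whenever $0<k<f$ and $y_k>y_{k+1}$.
\end{enumerate}
The \emph{value} of the walk is $z/Y_f$.
\end{definition}

\begin{proposition}\label{propWalk}
Suppose that the chain is critical and $n$ is not a power of two.
Then there are $f,g\geq1$ with $f-g=s(n)$ and a walk of length $f$ past $2^g$ whose value is at least the odd part of $n-2^\lambda$.
\end{proposition}

\begin{proof}
Put $\rho=n-2^\lambda>0$.
Since $n\neq2^d$, the set $E$ is not empty.
If $K\neq E$ and $e\in E\setminus K$, then $n_K\leq n-\varphi(e)<2^\lambda$.
In particular, $d<\lambda$.
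By Proposition~\ref{propTrunc}.\ref{itDiv}, for each initial $K$ the non-zero integer $2^\lambda-n_K$ satisfies
\begin{equation}\label{eqGap}
|2^\lambda-n_K|\geq2^{v(2^\lambda-n_K)}\geq2^{d-2u}Y(K).
\end{equation}
As $\rho=(n-n_K)-(2^\lambda-n_K)$, Proposition~\ref{propTrunc}.\ref{itSize} now yields
\begin{align}
\rho&\leq2^dP(E)-2^\lambda,\label{eqR1}\\
\rho&<2^d\big(P(E)-P(K)\big)&&\text{if $K\neq E$,}\label{eqR2}\\
\rho&\leq2^d\big(P(E)-P(K)\big)-2^{d-2u}Y(K)&&\text{if $K\neq E$ is initial.}\label{eqR3}
\end{align}

We absorb the factor $2^{-2u}$ by adding $2u$ steps.
Set
\[f=|E|+2u,\qquad g=\lambda-d+u,\qquad z=\rho/2^{d-u}.\]
Then $f,g\geq1$, and $f-g=r-\lambda=s(n)$ by \eqref{eqLength}.
Let $y_1,\dots,y_f$ consist of $2u$ copies of $1/2$, followed by the numbers $y_e$ in non-increasing order.
For $2u\leq k\leq f$, let $K_k$ be the set of jumps listed among the first $k$ entries, so that
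\[P_k=(9/4)^uP(K_k)\qquad\text{and}\qquad Y_k=4^{-u}Y(K_k).\]

Divide \eqref{eqR1}--\eqref{eqR3} by $2^{d-u}$, and note that $2^u\leq(9/4)^u$ and $2^{-u}\geq4^{-u}$.
Then \eqref{eqR1} gives \ref{W1}, and \eqref{eqR2} for $K=K_{f-1}$ gives \ref{W2}.
If $0<k<f$ and $y_k>y_{k+1}$, then $k\geq2u$ and $K_k=\{e\in E:y_e\geq y_k\}$ is initial and different from $E$, so \eqref{eqR3} gives \ref{W3}.
Finally, the value of the walk is $\rho/(2^{d-3u}Y(E))$, which is at least $\rho/2^{v(\rho)}$ by \eqref{eqGap} for $K=E$.
\end{proof}

\section{Maximality of the Fermat Walk}\label{secMax}

There is a greedy way to approach $2$ from below subject to $P_k+Y_k\leq2$, which is to keep equality at every step.
It is given by $y_i=2^{-2^{i-1}}$, and then
\[P_k/Y_k=3\cdot5\cdot17\cdots(2^{2^{k-1}}+1)=2^{2^k}-1.\]
In this section we show that this product of Fermat numbers, for $k=f-g$, bounds the value of every walk of length $f$ past $2^g$, except when $(f,g)=(4,2)$.

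Fix such a walk and let $R$ be its value.
Put $x_i=1+1/y_i$, so that $3\leq x_1\leq\dots\leq x_f$, and define
\[A_k=\prod_{i\leq k}x_i=\frac{P_k}{Y_k},\qquad Q_k=\prod_{k<i\leq f}\Big(1-\frac1{x_i}\Big)=\frac{P_k}{P_f}.\]
After division by $Y_f$, the conditions of Definition~\ref{defWalk} become
\begin{align}
R&\leq A_f(1-2^gQ_0),\label{eqX1}\\
R&<A_{f-1},\label{eqX2}\\
R&\leq A_f\big(1-(1+1/A_k)Q_k\big)\qquad\text{if $0<k<f$ and $x_k<x_{k+1}$.}\label{eqX3}
\end{align}

\subsection{A Comparison Lemma}

The next lemma allows us to replace a final segment of the walk by a sequence with smaller partial products.

\begin{lemma}\label{lemCompare}
Let $0\leq k<f$ and $\Gamma>0$ be such that $R\leq A_f(1-\Gamma Q_k)$.
Suppose that the real numbers $\xi_i>1$, for $k<i<f$, satisfy
\begin{enumerate}
\item $\xi_{k+1}\cdots\xi_j\leq x_{k+1}\cdots x_j$ whenever $k<j<f$, and
\item $\Gamma\prod_{k<i<f}(1-1/\xi_i)>1$.
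\end{enumerate}
Then $R<A_k\prod_{k<i<f}\xi_i$.
\end{lemma}

\begin{proof}
For $k\leq j<f$, let $D_j=\sum_{k<i\leq j}\ln(x_i/\xi_i)\geq0$, and put $D=D_{f-1}$.
The function $t\mapsto\ln(1-\exp(-t))$ is concave for $t>0$, and its derivative at $\ln x$ is $1/(x-1)$.
Using the tangent at $\ln x_i$ and then summing by parts, we get
\begin{align*}
\sum_{k<i<f}\ln\frac{1-1/x_i}{1-1/\xi_i}&\geq\sum_{k<i<f}\frac{D_i-D_{i-1}}{x_i-1}\\
&=\frac D{x_f-1}+\sum_{k<i<f}D_i\Big(\frac1{x_i-1}-\frac1{x_{i+1}-1}\Big)\geq\frac D{x_f-1}.
\end{align*}
By the second assumption, $T=\Gamma\prod_{k<i<f}(1-1/x_i)$ therefore satisfies
\[T>\exp\Big(\frac D{x_f-1}\Big)\geq1+\frac D{x_f-1}.\]
It follows that
\begin{align*}
R&\leq A_f\big(1-T(1-1/x_f)\big)=A_{f-1}\big(1-(T-1)(x_f-1)\big)\\
&<A_{f-1}(1-D)\leq A_{f-1}\exp(-D)=A_k\prod_{k<i<f}\xi_i.\qedhere
\end{align*}
\end{proof}

\subsection{The Canonical Walk}

Define $B_k=2^{2^{k+1-g}}$, a real number greater than $1$.
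Our goal is to show that $R<B_{f-1}-1$.
Since $B_{k+1}=B_k^2$, for $k\leq j$ we have
\begin{align}
\prod_{k<i\leq j}(B_{i-1}+1)&=\frac{B_j-1}{B_k-1},\label{eqF1}\\
\prod_{k<i\leq j}\Big(1-\frac1{B_{i-1}+1}\Big)&=\frac{1-1/B_k}{1-1/B_j}>1-\frac1{B_k}.\label{eqF2}
\end{align}
For general $g$, the canonical walk takes steps with $x_i=3$ for as long as it can, and then joins the Fermat sequence.
The following estimates show that there is room to do so.

\begin{lemma}\label{lemNumbers}
Let $p$ be the greatest integer with $(3/2)^p<2^g$, and let $C=2^{g+p}$.
Then
\begin{enumerate}
\item\label{itJoin} $B_p^2(C-3^p)\geq C(3^p+1)$, and
\item\label{itShort} $3^{p+1}-2C<B_p-1$ if $g\neq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $g\leq4$, both claims can be read off the following table.
\[\begin{array}{c|ccccc}
g&p&3^p&C&B_p&3^{p+1}-2C\\\hline
1&1&3&4&4&1\\
2&3&27&32&16&17\\
3&5&243&256&256&217\\
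4&6&729&1024&256&139
\end{array}\]
Let $g\geq5$ and $t=p+1-g$.
From $(3/2)^{p+1}\geq2^g$ and $(3/2)^5<2^3$ we obtain $p+1>5g/3$, so $t>2g/3$ and $t\geq4$.
Hence $g+p=2g+t-1<4t\leq2^t$, which means that $C<B_p$.
Since $3^p\leq C-1$, we have $B_p^2(C-3^p)>C^2\geq C(3^p+1)$ and $3^{p+1}-2C\leq C-3<B_p-1$.
\end{proof}

\begin{theorem}\label{theoWalk}
If $(f,g)\neq(4,2)$, then every walk of length $f$ past $2^g$ has value less than $2^{2^{f-g}}-1$.
\end{theorem}

\begin{proof}
Let $p$ and $C$ be as in Lemma~\ref{lemNumbers}.
By \ref{W1}, $(3/2)^f\geq P_f>2^g$, so $f\geq p+1$.
We show that $R<B_{f-1}-1$ in each of three cases.
\begin{Cases}
\item ($A_k\leq B_k-1$ for some $k$ with $0<k<f$).
Take the greatest such $k$.
If $k=f-1$, we are done by \eqref{eqX2}.
Otherwise,
\begin{equation}\label{eqAhead}
x_{k+1}\cdots x_j=\frac{A_j}{A_k}>\frac{B_j-1}{B_k-1}\qquad\text{for }k<j<f.
\end{equation}
In particular $x_{k+1}>B_k+1>A_k\geq x_k$, so \eqref{eqX3} is available.
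Apply Lemma~\ref{lemCompare} with $\Gamma=1+1/A_k$ and $\xi_i=B_{i-1}+1$.
Its first assumption follows from \eqref{eqF1} and \eqref{eqAhead}, and its second from \eqref{eqF2} and $\Gamma\geq B_k/(B_k-1)$.
We obtain
\[R<A_k\,\frac{B_{f-1}-1}{B_k-1}\leq B_{f-1}-1.\]

\item ($f=p+1$).
Then $g\neq2$, as otherwise $(f,g)=(4,2)$.
By \eqref{eqX1},
\[R\leq\prod_{i\leq f}x_i-2^g\prod_{i\leq f}(x_i-1).\]
The derivative of the right-hand side with respect to $x_j$ is $\prod_{i\neq j}x_i-2^g\prod_{i\neq j}(x_i-1)$.
This is negative throughout $[3,\infty)^f$, because $(3/2)^{f-1}<2^g$.
Hence $R\leq3^{p+1}-2C<B_{f-1}-1$ by Lemma~\ref{lemNumbers}.\ref{itShort}.

\item ($f>p+1$, and $A_j>B_j-1$ whenever $0<j<f$).
Write $B=B_{p+1}=B_p^2$, and for $0<i<f$ define
\[\xi_i=\begin{cases}
3&\text{if }i\leq p,\\
(B-1)/3^p&\text{if }i=p+1,\\
B_{i-1}+1&\text{if }i>p+1.
\end{cases}\]
By \eqref{eqF1}, $\xi_1\cdots\xi_j$ equals $3^j$ for $j\leq p$ and $B_j-1$ for $p<j<f$.
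In both cases it is at most $A_j$.
Lemma~\ref{lemNumbers}.\ref{itJoin} can be rewritten as $C(B-1-3^p)\geq3^pB$.
This shows that $\xi_{p+1}>1$ and, together with \eqref{eqF2}, that
\[2^g\prod_{0<i<f}\Big(1-\frac1{\xi_i}\Big)>\frac C{3^p}\cdot\frac{B-1-3^p}{B-1}\cdot\frac{B-1}B\geq1.\]
In view of \eqref{eqX1}, Lemma~\ref{lemCompare} applies with $k=0$ and $\Gamma=2^g$, and gives $R<\xi_1\cdots\xi_{f-1}=B_{f-1}-1$.\qedhere
\end{Cases}
\end{proof}

The exception is necessary, since four steps with $y_i=1/2$ and $z=17/16$ form a walk past $4$ of value $17$.
This is the only reason why we need Theorem~\ref{theoKnuth}.

\section{The Knuth--Stolarsky Inequality}\label{secProof}

We now combine the two halves of the argument.

\begin{proof}[Proof of Theorem~\ref{theoMain}]
We use induction on $n$, and write $s=s(n)$.
The claim is clear if $n$ is a power of two, and follows from Theorem~\ref{theoKnuth} if $s=2$, so assume that neither holds.
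Fix a shortest chain for $n$ and a choice of parents.
\begin{Cases}
\item (the chain is not critical).
Write $n=n'+n''$ as in Proposition~\ref{propSplit}.
By Lemma~\ref{lemBase} and the induction hypothesis,
\[\nu(n)\leq\nu(n')+\nu(n'')\leq2^{s-1}+2^{s-1}=2^s.\]

\item (the chain is critical).
Let $\rho=n-2^{\lambda(n)}$.
The walk given by Proposition~\ref{propWalk} has $f-g=s\neq2$, so by Theorem~\ref{theoWalk} the odd part of $\rho$ is less than $2^{2^s}-1$.
The latter is the least number with at least $2^s$ binary ones.
Hence $\nu(\rho)\leq2^s-1$, and $\nu(n)=1+\nu(\rho)\leq2^s$.\qedhere
\end{Cases}
\end{proof}

The theorem is sharp for every $s$.
Indeed, let $\Phi_s=2^{2^s}-1=\prod_{i<s}(2^{2^i}+1)$.
Then $\ell(\Phi_s)\leq\sum_{i<s}(2^i+1)=\lambda(\Phi_s)+s$, while $\nu(\Phi_s)=2^s$, so that $s(\Phi_s)=s$.
These numbers also show that we have found the best constant in Sch\"onhage's inequality.

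\begin{corollary}
For all $n\geq1$, $\ell(n)>\log n+\log\nu(n)-1$, and $1$ cannot be replaced by a smaller constant.
\end{corollary}

\begin{proof}
We have $\lambda(n)>\log n-1$, and $\log\Phi_s+\log\nu(\Phi_s)-\ell(\Phi_s)$ tends to $1$.
\end{proof}

The Scholz--Brauer conjecture asserts that $\ell(2^q-1)\leq q-1+\ell(q)$, and Stolarsky \cite{Stolarsky} was concerned with how close this is to an equality.
We obtain equality for infinitely many $q$.

\begin{corollary}
For all $q\geq1$, $\ell(2^q-1)\geq q-1+\lceil\log q\rceil$.
If $\nu(q)\leq2$, then $\ell(2^q-1)=q-1+\ell(q)$.
\end{corollary}

\begin{proof}
The first claim is Theorem~\ref{theoMain} for $n=2^q-1$.
If $\nu(q)\leq2$, then $\ell(q)=\lceil\log q\rceil$, so it remains to exhibit a chain.
For $q=2^a$ we did so above, and that chain passes through $\Phi_b$ for every $b<a$.
For $q=2^a+2^b$ with $b<a$, extend it by doubling $2^b$ times and adding $\Phi_b$.
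The total length is $q+a=q-1+\lceil\log q\rceil$.
\end{proof}

Finally, Theorem~\ref{theoMain} is itself a statement of base-change maximality.
Once the leading digits are aligned, $\Phi_s$ is maximal among all numbers with $s$ small steps, simultaneously in every base.

\begin{corollary}
If $s(n)=s$, then for every real $b\geq1$,
\[b^{-\lambda(n)}\cdot{\uparrow}^b_2n\leq b^{-\lambda(\Phi_s)}\cdot{\uparrow}^b_2\Phi_s.\]
\end{corollary}

\begin{proof}
The left-hand side is a sum of at most $2^s$ terms $b^{-j}$ with distinct integers $j\geq0$, and the right-hand side is $\sum_{j<2^s}b^{-j}$.
\end{proof}

\section{Order Types of Defects}\label{secDefects}

Let $\mathcal D=\{\delta(n):n\geq1\}$.
Altman \cite{Altman} proved that $\mathcal D$ is well-ordered, with order type $\omega^\omega$.
He conjectured that $\mathcal D\cap[0,k]$ has order type $\omega^k$ for each natural number $k$, and proved this for $k\leq2$; see also \cite{AltmanArias}.
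The upper bound is the part that was missing, and it follows from our count of paths.

We use two standard facts \cite{Carruth,JonghParikh} about subsets of a linear order.
First, a finite union of well-ordered sets of order type less than $\omega^k$ is well-ordered, with order type less than $\omega^k$.
Second, the image of $\mathbb N^j$ under a map which is weakly increasing in each argument is well-ordered, with order type at most $\omega^j$.

\begin{theorem}
For every $k\in\mathbb N$, the set $\mathcal D\cap[0,k]$ has order type $\omega^k$.
\end{theorem}

\begin{proof}
The case $k=0$ is trivial, so let $k\geq1$.
Only powers of two have integer defects, so $k\notin\mathcal D$.
For the upper bound, it thus suffices to show that $\mathcal D\cap[0,\zeta]$ has order type less than $\omega^k$ for each real $\zeta<k$.

For each $n$ with $\delta(n)\leq\zeta$, fix a shortest chain and use the notation of Section~\ref{secLevels}.
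List the jumps as $e_1,\dots,e_F$, and put $\Delta_i=e_i^+-e_i^-$.
By \eqref{eqLength}, $\delta(n)=F+u-\log(n/2^d)$.
Proposition~\ref{propTrunc} gives $n/2^d\leq(3/2)^F$, so $u+F\log(4/3)\leq\zeta$, and $F$ and $u$ are bounded.
Moreover, $n/2^d=\pi(2^{-\Delta_1},\dots,2^{-\Delta_F})$, where
\[\pi(X_1,\dots,X_F)=\sum_{S\subseteq E}\frac{w(S)}{2^d}\prod_{e_i\in S}\big(2^{\Delta_i}X_i\big).\]
This polynomial has constant term $1$.
By Lemma~\ref{lemRoute} and $0\leq\eta(S)\leq F$, its coefficients are integer multiples of $2^{-F-2u}$ lying in $[0,1]$.
So only finitely many triples $(F,u,\pi)$ occur, and we may restrict our attention to one of them.

The function $\psi=F+u-\log\pi$ is uniformly continuous on $[0,1]^F$ and weakly decreasing in each argument, and $\delta(n)=\psi(2^{-\Delta_1},\dots,2^{-\Delta_F})$.
If we replace $k$ of these arguments by $0$, then $\pi$ takes a value $n_K/2^d$ with $|E\setminus K|=k$.
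By Lemma~\ref{lemDelete}, $n_K\leq2^{r-k}$, so $\psi$ then takes a value of at least $k$.
Since $\zeta<k$, uniform continuity gives a number $N$, independent of $n$, such that at most $k-1$ of the $\Delta_i$ exceed $N$.
There are finitely many ways to choose which $\Delta_i$ exceed $N$ and to assign values to the others.
For each choice, $\delta(n)$ is a weakly increasing function of at most $k-1$ natural numbers.
Thus the defects in question lie in a finite union of sets of order type at most $\omega^{k-1}$, as required.

For the lower bound we follow \cite{Altman}.
The odd $n$ with $\nu(n)=k+1$ correspond to the tuples $0<t_1<\dots<t_k$ via $n/2^{\lambda(n)}=1+\sum_i2^{-t_i}$.
The numbers $-\log(n/2^{\lambda(n)})$ are ordered like these tuples under the lexicographic order, and so have order type $\omega^k$.
The binary method gives $s(n)\leq k$ for all these $n$.
If we partition them according to $s(n)$, one of the finitely many classes must therefore still have order type $\omega^k$.
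Since $\delta(n)=s(n)-\log(n/2^{\lambda(n)})$, its defects form a subset of $\mathcal D\cap[0,k]$ of the same order type.
\end{proof}

\section{Concluding Remarks}

The Knuth--Stolarsky inequality holds for two different reasons.
If a chain has room to spare above $2^{\lambda(n)}$, then $n$ is a sum of two numbers with fewer small steps, and carries play no role.
If it has no such room, then $n-2^{\lambda(n)}$ has too few significant binary digits to hold $2^{s(n)}$ ones, apart from the exceptional case covered by Knuth's theorem.
In neither situation do we need to follow individual carries or to classify chains.
As with Goodstein walks, it is enough to identify one extremal process and compare all others with it.

Sch\"onhage \cite{Schonhage} also proved a lower bound for chains in which subtraction is allowed.
Our splitting argument and our size estimates rely on all paths being counted with the same sign, and we do not know whether the method gives a sharp bound in that setting.
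It would also be interesting to describe all $n$ with $\nu(n)=2^{s(n)}$.
By Proposition~\ref{propSplit}, every such number either has a critical chain or is a sum, without carries, of two such numbers with one small step fewer, so the critical chains are the natural place to start.

\end{document}
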